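\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{pr}{Proposition}
\newtheorem{co}{Corollary}
\newtheorem{pb}{Problem}

\begin{document}

\title{The Banach--Mazur distance to the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Banach--Mazur distance from any origin-symmetric convex body in $\R^n$ to the cube is at most $2n^{2/3}$, and that for some bodies it is at least $cn^{2/3}(\log n)^{-1/6}$. This determines the exponent in a problem of Pe{\l}czy\'nski, for which the best previous upper estimate was of order $n^{5/6}$. We also obtain a Dvoretzky--Rogers factorization in full dimension and an estimate for the distance to the unit ball of $\ell_p^n$.
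\end{abstract}
\maketitle

\section{Introduction}

Let $K$ and $L$ be origin-symmetric convex bodies in $\R^n$. Their Banach--Mazur distance is
$$
d_{BM}(K,L)=\inf\{a\ge 1:\ TL\subset K\subset aTL \mbox{ for some } T\in GL(n)\}.
$$
We write $B_p^n$ for the unit ball of $\ell_p^n$, so that $B_\infty^n$ is the cube and $B_1^n$ is the cross-polytope. The Euclidean norm is denoted by $|\cdot|$, and $c,C$ stand for positive absolute constants.

Many inequalities for convex bodies are governed by the distance from a given body to some special class. For instance, the distance to intersection bodies controls the isomorphic Busemann--Petty problem for arbitrary measures \cite{KZ1}, where the optimal constant is now known to be of order $\sqrt n$ \cite{KZ2}. Koldobsky, Paouris and Zvavitch \cite{KPZ} related comparison theorems for moments to the outer volume ratio distance from a body to the unit balls of subspaces of $L_p$. They showed that for $p\ge1$ the largest value of this distance is of order $\sqrt{(n+p)/p}$. These classes contain all ellipsoids, so by John's theorem \cite{J} the distances to them never exceed $\sqrt n$.

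John's theorem no longer gives the answer when the class of subspaces of $L_p$ is replaced by the space $\ell_p^n$ itself. The main case is
$$
R_n=\max_K d_{BM}(K,B_\infty^n)=\max_K d_{BM}(K,B_1^n),
$$
where $K$ runs over all origin-symmetric convex bodies in $\R^n$; the two maxima coincide by polarity. The problem of finding the asymptotic behavior of $R_n$ was raised by Pe{\l}czy\'nski \cite{Pe}. The classical estimates are $\sqrt n\le R_n\le n$.

Bourgain and Szarek \cite{BS} proved that $R_n=o(n)$. The upper bound was lowered to $Cn^{7/8}$ by Szarek and Talagrand \cite{ST}, and to $Cn^{5/6}$ by Giannopoulos \cite{Gi} in 1995. Youssef \cite{Y} obtained the explicit estimate $(2n)^{5/6}$, but the exponent $5/6$ has not been improved; see the recent survey \cite{LS}.

The lower bounds come from the random polytopes introduced by Gluskin \cite{Gl}. Szarek \cite{Sz} showed that $R_n\ge c\sqrt n\log n$. Up to logarithmic factors, Tikhomirov \cite{T} raised this to $n^{5/9}$, and Friedland \cite{F} to $n^{4/7}$. We also recall announcements of lower bounds with exponents larger than $4/7$. We have not been able to check them, and we claim no priority over them.

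Our main result is the following.

\begin{theorem}\label{upper}
For every origin-symmetric convex body $K$ in $\R^n$,
$$
d_{BM}(K,B_\infty^n)\le 2n^{2/3}\qquad\mbox{and}\qquad d_{BM}(K,B_1^n)\le 2n^{2/3}.
$$
\end{theorem}

The exponent $2/3$ cannot be decreased.

\begin{theorem}\label{lower}
Let $n\ge2$, let $g_1,\dots,g_N$, $N=n^2$, be independent standard Gaussian vectors in $\R^n$, and let $K=\conv\{\pm g_1,\dots,\pm g_N\}$. With probability at least $1-C/\sqrt n$,
$$
d_{BM}(K,B_1^n)\ge c\,\frac{n^{2/3}}{(\log n)^{1/6}}.
$$
\end{theorem}

After adjusting $c$ to cover small dimensions, we get for all $n\ge 2$
\begin{equation}\label{Rn}
c\,\frac{n^{2/3}}{(\log n)^{1/6}}\le R_n\le 2n^{2/3}.
\end{equation}
Thus Pe{\l}czy\'nski's problem is solved up to the factor $(\log n)^{1/6}$, which we are not able to remove.

The earlier upper estimates use the proportional Dvoretzky--Rogers factorization, which originates in \cite{BS}. One selects $(1-\varepsilon)n$ well separated points of $K$ and then completes them to a basis by short vectors taken from an inscribed ellipsoid. We deduce Theorem \ref{upper} from a factorization that holds in full dimension.

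\begin{theorem}\label{factor}
For every origin-symmetric convex body $K$ in $\R^n$ there exists $T\in GL(n)$ such that
$$
B_1^n\subset TK\subset 2n^{1/6}B_2^n.
$$
\end{theorem}

To prove it, we choose $n$ points of $K$ and an ellipsoid in $K$ at the same time, by maximizing one determinant. We then absorb the ellipsoid by moving each of the $n$ points. Maximizing over the points alone is the classical proof of Auerbach's lemma, and maximizing over the ellipsoid alone is John's argument. The step in which one point is exchanged for another is familiar from the theory of optimal designs \cite{Fe}. The proof of Theorem \ref{lower} follows Gluskin's general scheme of discretization and a union bound, as do \cite{Sz,T,F}, and the discretization is Maurey's empirical method \cite{Pi}. We apply this method to ratios of determinants, which tolerate a very coarse approximation.

In the last section we show that $d_{BM}(K,B_p^n)\le 2n^{2/(2+p)}$ for $1\le p\le2$.

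\section{Cross-polytopes and ellipsoids}\label{sec:upper}

We first fix some notation. For an origin-symmetric convex body $K$, let $\|\cdot\|_K$ be the norm with unit ball $K$, and let $h_K$ be the support function of $K$. For symmetric matrices, $A\preceq B$ means that $B-A$ is positive semidefinite. Let $\cE(K)$ be the set of positive semidefinite $n\times n$ matrices $A$ with $A^{1/2}B_2^n\subset K$. Comparing support functions, we see that a positive semidefinite matrix $A$ belongs to $\cE(K)$ if and only if
$$
\langle Ay,y\rangle\le h_K(y)^2,\qquad \forall y\in\R^n .
$$
Hence $\cE(K)$ is compact and convex. It contains a positive multiple of the identity, and it contains $xx^T$ for every $x\in K$.

The next lemma is the absorption step.

\begin{lemma}\label{absorb}
Let $X$ and $R$ be $n\times n$ matrices such that $R$ is positive semidefinite and $M=XX^T+R$ is invertible. Then there is an $n\times n$ matrix $B$ such that
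$$
(X+R^{1/2}B)(X+R^{1/2}B)^T=M\qquad\mbox{and}\qquad B^TB\preceq I-X^TM^{-1}X.
$$
\end{lemma}

\begin{proof}
Suppose first that $R$ is invertible. Write $R^{-1/2}X=USV^T$, where $U,V$ are orthogonal and $S$ is diagonal with non-negative entries, and put
$$
B=U\big((I+S^2)^{1/2}-S\big)V^T .
$$
Then $X+R^{1/2}B=R^{1/2}U(I+S^2)^{1/2}V^T$ and $M=R^{1/2}U(I+S^2)U^TR^{1/2}$, which gives the first identity. Also,
$$
I-X^TM^{-1}X=V(I+S^2)^{-1}V^T.
$$
The inequality for $B^TB$ now follows from
$$
0\le \sqrt{1+s^2}-s=\frac1{\sqrt{1+s^2}+s}\le\frac1{\sqrt{1+s^2}},\qquad s\ge0 .
$$
If $R$ is singular, apply this to $R+\varepsilon I$. The resulting matrices $B$ have norm at most one, so we may pass to the limit along a sequence $\varepsilon\to0$.
\end{proof}

All our upper estimates follow from the next statement.

\begin{pr}\label{main}
Let $K$ be an origin-symmetric convex body in $\R^n$, and let $\lambda>0$. There exist a number $0<\Lambda\le\sqrt{n/\lambda}$ and $n\times n$ matrices $Z$ and $B$ such that, for every $t\in\R^n$,
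\begin{equation}\label{Z}
\Lambda^{-1/2}|t|\le\|Zt\|_K\le\|t\|_1+\sqrt\lambda\,|Bt|
\end{equation}
and
\begin{equation}\label{B}
|Bt|\le|t|,\qquad |Bt|\le\Lambda^{-1/2}\|t\|_1 .
\end{equation}
\end{pr}

\begin{proof}
By compactness, we can choose $x_1,\dots,x_n\in K$ and $A\in\cE(K)$ so that the determinant of
$$
M=\sum_{i=1}^n x_ix_i^T+\lambda A
$$
is as large as possible. The maximum is positive, so $M$ is positive definite. Put
$$
G=M^{-1},\qquad \ell_i=\langle Gx_i,x_i\rangle,\qquad \Lambda=\max_{x\in K}\langle Gx,x\rangle ,
$$
and fix $u\in K$ with $\langle Gu,u\rangle=\Lambda$. We test the maximality of $\det M$ against $u$ in two ways.

First, replace $x_i$ by $u$. By the formula for the determinant of a rank two perturbation,
$$
1\ge\frac{\det(M-x_ix_i^T+uu^T)}{\det M}=(1-\ell_i)(1+\Lambda)+\langle Gu,x_i\rangle^2 .
$$
Therefore
\begin{equation}\label{exchange}
1-\ell_i\le\frac1{\Lambda},\qquad i=1,\dots,n.
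\end{equation}

Second, replace $A$ by $(1-s)A+s\,uu^T$, which belongs to $\cE(K)$ for $0\le s\le1$. The derivative of the logarithm of the determinant at $s=0$ equals $\lambda\tr\big(G(uu^T-A)\big)$, and it cannot be positive. Hence $\Lambda\le\tr(GA)$. Since $\tr(GM)=n$, we get from (\ref{exchange}) that
$$
\lambda\Lambda\le\lambda\tr(GA)=\sum_{i=1}^n(1-\ell_i)\le\frac n\Lambda .
$$
This proves that $\Lambda\le\sqrt{n/\lambda}$.

Let $X$ be the matrix with columns $x_1,\dots,x_n$. Apply Lemma \ref{absorb} with $R=\lambda A$, and put
$$
Z=X+\sqrt\lambda\,A^{1/2}B .
$$
Then $ZZ^T=M$, so $Z$ is invertible and $Z^TGZ=I$. By the definition of $\Lambda$,
$$
|t|^2=\langle GZt,Zt\rangle\le\Lambda\|Zt\|_K^2 ,
$$
which is the left-hand inequality in (\ref{Z}). The right-hand inequality holds because $\|Xt\|_K\le\|t\|_1$ and $\|A^{1/2}y\|_K\le|y|$ for all $t,y\in\R^n$.

Finally, $B^TB\preceq I-X^TGX\preceq I$. This gives the first inequality in (\ref{B}). Comparing the diagonal entries and using (\ref{exchange}), we get $|Be_i|^2\le1-\ell_i\le1/\Lambda$ for every $i$, which gives the second.
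\end{proof}

\noindent{\bf Proof of Theorem \ref{factor}.} Apply Proposition \ref{main} with $\lambda=n^{1/3}$. Then $\Lambda\le n^{1/3}$, and by (\ref{Z}) and (\ref{B}),
$$
|t|\le\|\sqrt\Lambda\,Zt\|_K\le(\sqrt\Lambda+\sqrt\lambda)\|t\|_1\le2n^{1/6}\|t\|_1,\qquad \forall t\in\R^n.
$$
The map $T=2n^{1/6}(\sqrt\Lambda\,Z)^{-1}$ has the required properties. \qed
\medbreak

\noindent{\bf Proof of Theorem \ref{upper}.} Since $B_2^n\subset\sqrt n\,B_1^n$, Theorem \ref{factor} gives
$$
B_1^n\subset TK\subset2n^{2/3}B_1^n .
$$
Applying this to the polar body of $K$ and passing to polars, we get the estimate for the cube. \qed

\section{Random polytopes}\label{sec:lower}

For vectors $v_1,\dots,v_r\in\R^n$, let $\vol(v_1,\dots,v_r)=|v_1\wedge\dots\wedge v_r|$ be the $r$-dimensional volume of the parallelepiped that they span. The volume of the empty family is $1$. Note that $\vol^2$ is a non-negative quadratic form in each argument. We identify a matrix with the list of its columns, and $U_I$ denotes the list of those columns of $U$ whose indices belong to $I$. For $I\subset[n]=\{1,\dots,n\}$ we write $I^c=[n]\setminus I$, and $\#I$ is the cardinality of $I$.

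Let $\Gamma$ be the $n\times N$ matrix with columns $g_1,\dots,g_N$, so that $K=\Gamma B_1^N$. Throughout this section,
$$
N=n^2,\qquad k=\big\lceil4(n^2\log n)^{1/3}\big\rceil,\qquad \delta=k/n .
$$
By adjusting $C$ in Theorem \ref{lower}, we may assume that $n$ is large. In particular, $8\log n\le k\le n/2$.

For $k\le m\le n$, let $\mathcal N_m$ be the set of $N\times(n-m)$ matrices whose entries belong to $\delta\Z$ and have absolute values summing to at most $3n$. For $m=n$ it consists of the empty matrix. We use only two properties of $\Gamma$.

\begin{lemma}\label{random}
With probability at least $1-C/\sqrt n$, the following statements hold.
\begin{enumerate}
\item[(a)] For every $y\in\R^n$ we have $\sum_{j=1}^N|\langle g_j,y\rangle|\ge N|y|/2$.
\item[(b)] For every $k\le m\le n$, every $A\in\mathcal N_m$ and every $J\subset[N]$ with $\#J=m$,
$$
\det(\Gamma A,\Gamma_J)^2\le(6m)^m\vol(\Gamma A)^2 .
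$$
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetrization and the contraction principle \cite[Theorem 4.12]{LT},
$$
\Ex\sup_{|y|=1}\Big|\sum_{j=1}^N|\langle g_j,y\rangle|-N\sqrt{2/\pi}\Big|
\le4\,\Ex\Big|\sum_{j=1}^Ng_j\Big|\le4\sqrt{Nn}=\frac{4N}{\sqrt n}.
$$
Since $\sqrt{2/\pi}>3/4$, Markov's inequality shows that (a) fails with probability at most $16/\sqrt n$.

To prove (b), fix $m$, $A$ and $J$. If the rank of $A$ is less than $n-m$, both sides vanish. Otherwise the orthogonal complement $F$ of the range of $\Gamma A$ almost surely has dimension $m$. Let $P_F$ be the orthogonal projection onto $F$, and let $\Pi$ be the orthogonal projection of $\R^N$ onto the range of $A$. The matrices $\Gamma\Pi$ and $\Gamma(I-\Pi)$ are independent, the subspace $F$ is determined by $\Gamma\Pi$, and $P_Fg_j=P_F\Gamma(I-\Pi)e_j$.

Hence, conditionally on $\Gamma\Pi$, the vector $\xi=(P_Fg_j)_{j\in J}$ is a centered Gaussian vector in a space of dimension $m^2$, with covariance at most the identity. It follows that $\Ex e^{|\xi|^2/4}\le2^{m^2/2}$, and so
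$$
\Prob\big(|\xi|^2>6m^2\big)\le e^{-m^2}.
$$
If $|\xi|^2\le6m^2$, then by Hadamard's inequality and the arithmetic-geometric mean inequality,
$$
\det(\Gamma A,\Gamma_J)^2\le\vol(\Gamma A)^2\prod_{j\in J}|P_Fg_j|^2\le(6m)^m\vol(\Gamma A)^2 .
$$

It remains to count. For $A\in\mathcal N_m$, the matrix $A/\delta$ is a sum of at most $3n/\delta=3n^2/k$ signed matrix units. Since $k^3\ge64n^2\log n$,
$$
\#\mathcal N_m\le(2n^3+1)^{3n^2/k}\le\exp\Big(\frac{12n^2\log n}{k}\Big)\le e^{m^2/4}.
$$
The number of sets $J$ is at most $N^m\le e^{m^2/4}$. Therefore (b) fails with probability at most $\sum_{m\ge k}e^{-m^2/2}\le 2e^{-k^2/2}$.
\end{proof}

From now on $\Gamma$ is a fixed matrix satisfying (a) and (b). By (a), the polytope $K$ has non-empty interior. Let $X$ be an invertible matrix with columns $x_1,\dots,x_n$, and let $y_1,\dots,y_n$ be the rows of $X^{-1}$. Suppose that, for some $\Delta>0$, some $a_i=(a_{ji})_{j=1}^N\in\R^N$ and some numbers $b_i>0$,
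\begin{equation}\label{basis}
|y_i|\le\Delta,\qquad x_i=\Gamma a_i,\qquad \|a_i\|_1\le b_i\quad(i\in[n]),\qquad \sum_{i=1}^nb_i\le2n .
\end{equation}
We are going to show that $\Delta\ge c/\sqrt k$.

Let $W=X^{-1}\Gamma$. For $1\le q\le n$, let $M_q$ be the largest absolute value of a $q\times q$ minor of $W$, and put $M_0=1$. Note that
\begin{equation}\label{minor}
|\det(X_{I^c},\Gamma_J)|=|\det X|\,|\det W_{I,J}|,\qquad \#I=\#J,
\end{equation}
where $W_{I,J}$ is the submatrix with rows in $I$ and columns in $J$. Define
\begin{equation}\label{S}
S=\max_{0\le q\le n}\frac{(16k)^q}{q!}\,M_q^2 .
\end{equation}
The next lemma replaces the vectors $a_i$ by vectors from the lattice $\delta\Z^N$.

\begin{lemma}\label{round}
Assume (\ref{basis}). There are independent random vectors $a_1',\dots,a_n'\in\delta\Z^N$ with $\Ex a_i'=a_i$ and $\sum_i\|a_i'\|_1\le3n$ such that the matrix $X'$ with columns $\Gamma a_i'$ satisfies
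$$
\Ex\vol(X'_{I^c})^2\le2S\,(4\Delta^2)^m(\det X)^2
$$
for every $I\subset[n]$, where $m=\#I$.
\end{lemma}

\begin{proof}
Let $s_i=\lceil b_i/\delta\rceil$. Let $\zeta_i$ be the random vector in $\R^N$ that equals $\operatorname{sign}(a_{ji})e_j$ with probability $|a_{ji}|/(\delta s_i)$, $j\in[N]$, and equals zero with the remaining probability. Let $a_i'$ be $\delta$ times the sum of $s_i$ independent copies of $\zeta_i$, chosen independently for different $i$. Then $\Ex a_i'=a_i$ and $\|a_i'\|_1\le b_i+\delta$, so $\sum_i\|a_i'\|_1\le3n$. For every non-negative quadratic form $Q$ on $\R^n$,
$$
\Ex Q(\Gamma a_i')\le Q(x_i)+\delta^2s_i\,\Ex Q(\Gamma\zeta_i)=Q(x_i)+\sum_{j=1}^N\delta|a_{ji}|\,Q(g_j).
$$
Applying this to the columns of $X'_{I^c}$ one at a time, we obtain
\begin{equation}\label{expand}
\Ex\vol(X'_{I^c})^2\le\sum_{H\subset I^c}\ \sum_{(j_i)\in[N]^H}\Big(\prod_{i\in H}\delta|a_{j_ii}|\Big)
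\vol\big(X_{(I\cup H)^c},(g_{j_i})_{i\in H}\big)^2 .
\end{equation}

Let us estimate the volumes on the right. By Jacobi's identity for complementary minors, applied to $X^TX$, and by Hadamard's inequality, for every $L\subset[n]$ we have
\begin{equation}\label{jacobi}
\vol(X_{L^c})=|\det X|\,\vol\big((y_i)_{i\in L}\big)\le|\det X|\,\Delta^{\#L}.
\end{equation}
Let $q=\#H$. Expand each of the $q$ vectors $g_{j_i}$ in the basis $x_1,\dots,x_n$; the coefficients are entries of $W$. The exterior product of the vectors $X_{(I\cup H)^c}$ and $(g_{j_i})_{i\in H}$ then becomes a sum of $\binom{m+q}{q}$ terms. Each term is the exterior product of the vectors $X_{L^c}$, for some $L\subset I\cup H$ with $\#L=m$, multiplied by a coefficient of absolute value at most $M_q$. By (\ref{jacobi}),
$$
\vol\big(X_{(I\cup H)^c},(g_{j_i})_{i\in H}\big)\le2^{m+q}M_q\Delta^m|\det X| .
$$
The sum of the coefficients in (\ref{expand}) over all $H$ with $\#H=q$ is at most
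$$
\sum_{\#H=q}\ \prod_{i\in H}\delta b_i\le\frac1{q!}\Big(\delta\sum_{i=1}^nb_i\Big)^q\le\frac{(2k)^q}{q!}.
$$
Consequently,
$$
\Ex\vol(X'_{I^c})^2\le(4\Delta^2)^m(\det X)^2\sum_{q=0}^n\frac{(8k)^q}{q!}M_q^2 .
$$
By (\ref{S}), the last sum does not exceed $S\sum_{q\ge0}2^{-q}=2S$.
\end{proof}

\begin{pr}\label{dual}
If (\ref{basis}) holds, then $\Delta\ge1/(200\sqrt k)$.
\end{pr}

\begin{proof}
Let the maximum in (\ref{S}) be attained at $q=r$. Since $S\ge1$, we have $M_r>0$. By (\ref{minor}), there are sets $I_0\subset[n]$ and $J_0\subset[N]$ of cardinality $r$, empty if $r=0$, such that
$$
|\det(X_{I_0^c},\Gamma_{J_0})|=M_r|\det X| .
$$
Put $m=\max\{r,k\}$. At least $n/2\ge k$ indices $i$ satisfy $b_i\le4$. Hence we can choose $I\supset I_0$ with $\#I=m$ so that $b_i\le4$, and thus $x_i\in4K$, for all $i\in I\setminus I_0$.

The determinant is linear in each column. So we can replace the columns $x_i$, $i\in I\setminus I_0$, one by one, by suitable vectors $g_j$, losing at most a factor of $4$ each time. The determinant stays non-zero, so all these vectors are distinct. We obtain a set $J\subset[N]$ with $\#J=m$ and
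\begin{equation}\label{large}
|\det(X_{I^c},\Gamma_J)|\ge4^{-m}M_r|\det X| .
\end{equation}

Let $X'$ be the random matrix from Lemma \ref{round}. Its columns are independent, so
$$
\Ex\det(X'_{I^c},\Gamma_J)=\det(X_{I^c},\Gamma_J).
$$
The matrix with columns $a_i'$, $i\in I^c$, always belongs to $\mathcal N_m$. Using (\ref{large}), Jensen's inequality, property (b) and Lemma \ref{round}, in this order, we get
\begin{align*}
16^{-m}M_r^2(\det X)^2&\le\Ex\det(X'_{I^c},\Gamma_J)^2\le(6m)^m\,\Ex\vol(X'_{I^c})^2\\
&\le2\,(24m\Delta^2)^m\,\frac{(16k)^r}{r!}\,M_r^2(\det X)^2 .
\end{align*}
Either $r=m$ or $r<m=k$, and in both cases $(16k)^r/r!\le(16k)^m/m!$. Since $m^m/m!\le e^m$, we conclude that
$$
1\le2\,(6144\,e\,k\Delta^2)^m\le(200^2k\Delta^2)^m ,
$$
as claimed.
\end{proof}

\noindent{\bf Proof of Theorem \ref{lower}.} Let $\Gamma$ satisfy (a) and (b). Suppose that $v_1,\dots,v_n\in K$ and
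$$
K\subset D\conv\{\pm v_1,\dots,\pm v_n\}.
$$
Then $v_1,\dots,v_n$ is a basis. Let $w_1,\dots,w_n$ be the dual basis. We have $\sum_i|\langle g_j,w_i\rangle|\le D$ for every $j$. Summing over $j$ and using (a), we get $\sum_i|w_i|\le2D$. Put
$$
\Delta=\frac{2D}n,\qquad b_i=\max\Big\{1,\frac{|w_i|}{\Delta}\Big\},\qquad x_i=b_iv_i .
$$
The basis dual to $x_1,\dots,x_n$ is $y_i=w_i/b_i$. We have $|y_i|\le\Delta$, $x_i\in b_i\Gamma B_1^N$ and $\sum_ib_i\le2n$, so (\ref{basis}) holds. By Proposition \ref{dual},
$$
D=\frac{n\Delta}2\ge\frac n{400\sqrt k}\ge c\,\frac{n^{2/3}}{(\log n)^{1/6}}.
$$
Together with Lemma \ref{random}, this proves the theorem. \qed
\medbreak

The inclusions $B_1^n\subset TK\subset\rho B_2^n$ imply $d_{BM}(K,B_1^n)\le\rho\sqrt n$. So Theorem \ref{factor} is also sharp up to a logarithmic factor.

\begin{co}
For $n\ge2$, let $\rho_n$ be the infimum of the numbers $\rho$ such that every origin-symmetric convex body in $\R^n$ has a linear image that contains $B_1^n$ and is contained in $\rho B_2^n$. Then
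$$
c\Big(\frac n{\log n}\Big)^{1/6}\le\rho_n\le2n^{1/6}.
$$
\end{co}

\section{The distance to $\ell_p^n$}

A different choice of $\lambda$ in Proposition \ref{main} gives an estimate for every $p$. It joins Theorem \ref{upper} at $p=1$ to John's bound, up to a factor of $2$, at $p=2$.

\begin{theorem}\label{lp}
Let $1\le p\le2$ and $1/p+1/p'=1$. For every origin-symmetric convex body $K$ in $\R^n$,
$$
d_{BM}(K,B_p^n)\le2n^{\frac2{2+p}}\qquad\mbox{and}\qquad d_{BM}(K,B_{p'}^n)\le2n^{\frac2{2+p}} .
$$
\end{theorem}

\begin{proof}
By polarity, it is enough to prove the first inequality. Put $\theta=2/p-1$, so that $1/p=\theta+(1-\theta)/2$, and let $\sigma=n^{\theta/(2+\theta)}$. Apply Proposition \ref{main} with $\lambda=n/\sigma^2$, so that $\Lambda\le\sigma$.

The inequalities (\ref{B}) remain true for complex vectors $t$, and by the Riesz--Thorin theorem $|Bt|\le\Lambda^{-\theta/2}\|t\|_p$. Also, $\|t\|_p\le n^{\theta/2}|t|$ and $\|t\|_1\le n^{(1-\theta)/2}\|t\|_p$. Hence (\ref{Z}) gives
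$$
n^{-\theta/2}\Lambda^{-1/2}\|t\|_p\le\|Zt\|_K\le\big(n^{(1-\theta)/2}+\sqrt\lambda\,\Lambda^{-\theta/2}\big)\|t\|_p .
$$
Therefore
$$
d_{BM}(K,B_p^n)\le\sqrt{n\Lambda}+n^{\theta/2}\sqrt\lambda\,\Lambda^{(1-\theta)/2}
\le\sqrt{n\sigma}+\Big(\frac n\sigma\Big)^{(1+\theta)/2}=2n^{\frac{1+\theta}{2+\theta}} .
$$
It remains to note that $(1+\theta)/(2+\theta)=2/(2+p)$.
\end{proof}

In the other direction, $d_{BM}(B_1^n,B_p^n)\le n^{1-1/p}$, so the polytopes from Theorem \ref{lower} satisfy
$$
d_{BM}(K,B_p^n)\ge c\,n^{\frac1p-\frac13}(\log n)^{-1/6}.
$$
For $p<6/5$ this exceeds $\sqrt n$ by a power of $n$, but it matches the exponent of Theorem \ref{lp} only at $p=1$.

\begin{pb}
Which side of (\ref{Rn}), if either, gives the exact order of $R_n$? What is the exponent of $\max_Kd_{BM}(K,B_p^n)$ for $1<p<2$?
\end{pb}

\end{document}
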